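# Brauer classes on K3 surfaces vanish modulo infinitely many primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reductions of a K3 surface defined over a number field. Frei, Hassett and Várilly-Alvarado raised the question of whether a given Brauer class becomes trivial modulo infinitely many primes. We show that this always happens on the geometric fibres, with no hypothesis on the surface, on its bad reduction, or on the order of the class. We deduce that the Picard number over the residue field itself jumps infinitely often, provided that the discriminant of the Picard lattice has a large enough prime factor.

**Contents.** 1. Introduction. 2. Review of orthogonal Shimura varieties. 3. Families of abelian varieties over a $p$-adic polydisc. 4. Heights of Hecke translates. 5. Local estimates. 6. Proof of the main result. 7. Concluding remarks. Appendix A. Counting lattice points.

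## 1. Introduction

A variety over a number field can acquire new algebraic cycles when it is reduced modulo a prime. The primes at which this happens often have density zero, so Chebotarev's theorem cannot show that there are infinitely many of them. Elkies ([Elk87]) proved such an infinitude statement for the supersingular primes of an elliptic curve over $\mathbb Q$. Charles ([Cha18]) treated pairs of elliptic curves by comparing a global height with its local contributions. His method was extended to abelian surfaces with real multiplication by Shankar–Tang ([ST20]), and to K3 surfaces by Shankar–Shankar–Tang–Tayou ([SSTT22]) and Tayou ([Tay22]). As a result, the geometric Picard number of every K3 surface is known to jump at infinitely many primes.

When the Picard group grows, the Brauer group shrinks. Frei, Hassett and Várilly-Alvarado ([FHV22]) studied the finer problem of making a *prescribed* Brauer class vanish. This amounts to prescribing the new divisor class modulo an integer. The purpose of this article (Theorem 1.3) is to show that this is always possible. Consequences for Picard numbers over the residue field are stated in §1.2, and one for cubic fourfolds in §1.3.

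### 1.1. Set-up

Let $Y$ be a K3 surface over a number field $k\subset\overline{\mathbb Q}\subset\mathbb C$, and put $\overline Y=Y_{\overline{\mathbb Q}}$. Fix a smooth projective model of $Y$ over an open subset of $\operatorname{Spec}\mathcal O_k$. For a prime $\mathfrak p$ in this subset and a prime $\mathfrak P\mid\mathfrak p$ of $\overline{\mathbb Q}$, let $Y_{\mathfrak p}$ be the fibre and $\overline Y_{\mathfrak P}$ the geometric fibre.

If $\mathfrak P\nmid N$, smooth proper base change identifies $H^2(\overline Y,\mu_N)$ with $H^2(\overline Y_{\mathfrak P},\mu_N)$. The Kummer sequence then gives a specialization map
$$\operatorname{Br}(\overline Y)[N]\longrightarrow \operatorname{Br}(\overline Y_{\mathfrak P})[N],\qquad \alpha\mapsto\alpha_{\mathfrak P}.$$

**Question 1.1** (cf. [FHV22], [MT25]). Given $\alpha\in\operatorname{Br}(\overline Y)$, is $\alpha_{\mathfrak P}=0$ for primes $\mathfrak P$ of infinitely many residue characteristics?

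**Remark 1.2.** If $\alpha$ comes from $\operatorname{Br}(Y)$, the vanishing of $\alpha_{\mathfrak P}$ depends only on $\mathfrak p$. For a class in $\operatorname{Br}(Y)$ one may also ask for the stronger property that its reduction $\alpha_{\mathfrak p}\in\operatorname{Br}(Y_{\mathfrak p})$ vanishes.

### 1.2. Main results

**Theorem 1.3.** *Let $Y$ be any K3 surface over a number field, and let $\alpha\in\operatorname{Br}(\overline Y)$. For infinitely many rational primes $p$ there is a prime $\mathfrak P\mid p$ with $\alpha_{\mathfrak P}=0$.*

Equivalently, every class in $H^2(\overline Y,\mu_N)$ becomes the Chern class of a line bundle in infinitely many characteristics. There are two consequences over the residue field.

**Corollary 1.4.** *Let $\alpha\in\operatorname{Br}(Y)$. Suppose either that all prime factors of the order of $\alpha$ exceed $23$, or that $\operatorname{Gal}(\overline{\mathbb Q}/k)$ acts trivially on $H^2(\overline Y,\mu_3)$. Then $\alpha_{\mathfrak p}=0$ in $\operatorname{Br}(Y_{\mathfrak p})$ for infinitely many $\mathfrak p$.*

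**Theorem 1.5.** *Let $\rho$ be the rank of $\operatorname{Pic}(\overline Y)$. If the discriminant of $\operatorname{Pic}(\overline Y)$ is divisible by a prime $r>23-\rho$, then*
$$\operatorname{rank}\operatorname{Pic}(Y_{\mathfrak p})>\operatorname{rank}\operatorname{Pic}(Y)$$
*for infinitely many $\mathfrak p$.*

The plan of the proof of Theorem 1.3 is that of [Cha18] and [ST20]. After enlarging $k$, the surface defines a $k$-point $P$ of a Shimura variety of dimension $19$. A nonzero class $\alpha$ singles out a family of special divisors, and a theorem of Bruinier provides a meromorphic modular form $\Psi$ of positive weight whose divisor is supported on this family.

For $\ell$ in a set of primes $\mathcal P$ of positive density, the point $P$ has $d_\ell\sim\ell^{19}$ Hecke translates $P_f$. For each place $v$ of $k$ put
$$F_v(\ell)=\sum_f\log\|\Psi(P_f)\|_v .$$
Let $n_v$ be the local degree of $k$ at $v$. In §4 we prove the following global estimate.

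**Theorem 1.6.** *There is $c>0$ such that $-\sum_v n_vF_v(\ell)\sim c\,\ell^{19}\log\ell$ as $\ell\to\infty$ in $\mathcal P$.*

In §5 we show that finitely many places cannot account for this growth.

**Theorem 1.7.** *Let $S$ be a finite set of places of $k$, and let $\epsilon>0$. For infinitely many $\ell\in\mathcal P$ we have $|F_v(\ell)|\le\epsilon\,\ell^{19}\log\ell$ for all $v\in S$.*

Theorem 1.3 follows because, outside a fixed finite set of places, $F_v(\ell)\ne0$ forces $\alpha$ to vanish above $v$.

### 1.3. Comparison with earlier work

Let $E_Y$ be the field of Hodge endomorphisms of the rational transcendental lattice of $Y$. When $E_Y$ is totally real and this space has odd dimension over $E_Y$, it is shown in [FHV22] that a Brauer class vanishes at a set of primes of positive density. In general the set of such primes can have density zero.

The closest earlier result is due to Maulik and Tayou ([MT25]). They answer Question 1.1 under additional hypotheses on the pair $(Y,\alpha)$, including a coprimality condition on the order of $\alpha$. Theorem 1.3 needs no such hypotheses. Applied to any $\alpha\neq0$, it also implies the theorem on geometric Picard numbers of [SSTT22] and [Tay22], which is not used in our proof. That theorem does not control the field of definition of the new classes, as Theorem 1.5 does.

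Several ideas below come from these papers. The lattice point counts follow [ST20] and [SSTT22], and the use of linear dependence among almost special vectors follows [SSTT22]. Definite lattices at places of bad reduction appear in [Tay22]. The height computation is of the kind carried out by Autissier ([Aut05]).

The main difference lies in the local analysis. At every finite place we work on one small polydisc in the generic fibre, and pass from it to the whole variety by an inequality of Izumi type. We therefore need no description of the integral model at primes dividing the level, and no boundary multiplicities of special divisors.

The application to rationality given in [FHV22] now yields infinitely many primes without any genericity assumption on the Hodge structure.

**Theorem 1.8.** *Let $W$ be a smooth cubic fourfold over a number field. Suppose that $W$ contains a plane, and that the quadric surface bundle obtained by projecting from this plane has a smooth discriminant sextic. Then the reduction of $W$ is geometrically rational at infinitely many primes.*

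*Proof.* Enlarge the number field so that the plane is defined over it. The double cover $Y$ of $\mathbb P^2$ branched along the sextic is a K3 surface, and the even Clifford algebra of the bundle defines $\alpha\in\operatorname{Br}(Y)[2]$. These constructions commute with reduction at almost all primes.

If $\alpha_{\mathfrak P}=0$, the generic quadric surface over $\overline{\mathbb F}_p(\mathbb P^2)$ has split even Clifford algebra. It therefore has a rational point, and so is rational. Now apply Theorem 1.3. ∎

## 2. Review of orthogonal Shimura varieties

Until the end of §6.1 we fix a class $\alpha\ne0$ in $\operatorname{Br}(\overline Y)$. We are free to replace $k$ by a finite extension. Implied constants never depend on $\ell$.

### 2.1. The Kuga–Satake family

Let $L\subset H^2(Y(\mathbb C),\mathbb Z(1))$ be the orthogonal complement of an ample class. Give it the quadratic form $Q(x)=-\frac12(x\cdot x)$, with bilinear form $[x,y]=-(x\cdot y)$. Then $V=L\otimes\mathbb Q$ has signature $(19,2)$.

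We have $\operatorname{Br}(\overline Y)=(H^2/\operatorname{Pic}\overline Y)\otimes\mathbb Q/\mathbb Z$. Hence there are $N\geq1$ and $x_0\in L$ such that $\alpha$ is the image of the class of $x_0$ in $H^2(\overline Y,\mu_N)$. Since $\alpha\ne0$,
$$x_0+NL\ \text{ contains no Hodge class.}\tag{2.1}$$

The group $\operatorname{GSpin}(V)$ acts on the Clifford algebra of $V$ by similitudes of a symplectic form. Fix a self-dual lattice for this form. Choose a neat compact open subgroup $K=\prod K_r$ with the following properties:

- it preserves the completions of this lattice and of $L$;
- it acts trivially on $(NL)^\vee/NL$;
- $K_r=\operatorname{GSpin}(L\otimes\mathbb Z_r)$ for almost all $r$.

Let $X/\mathbb Q$ be the Shimura variety of level $K$. It is smooth of dimension $19$. It carries a principally polarized abelian scheme $A$ of relative dimension $g=2^{20}$, and the map $X\to\mathcal A_{g,\mathbb Q}$ is finite. We recall the following facts ([MP16]).

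(a) On $X(\mathbb C)$ there is a variation $\mathbb L$ of integral Hodge structures of weight zero, with a trivialization $\mathbb L/N\cong L/N$. Its completions $\mathbb L_r$ are étale local systems on $X$ contained in $\operatorname{End}(V_rA)$. The trivialization is defined over $\mathbb Q$.

(b) Its de Rham realization $\mathcal V$ is a horizontal subbundle of $\operatorname{End}(H)$, where $H=H_1^{\rm dR}(A/X)$, and $x\circ x=Q(x)$ on $\mathcal V$. The line $\operatorname{Fil}^1\mathcal V$ is isotropic, with orthogonal complement $\operatorname{Fil}^0\mathcal V$. If $w$ is a local frame of $\operatorname{Fil}^1\mathcal V$, then $w$ and its $19$ first covariant derivatives form a frame of $\operatorname{Fil}^0\mathcal V$.

(c) The Hodge classes in $\mathbb L_y$ are Rosati-symmetric elements of $\operatorname{End}(A_y)\otimes\mathbb Q$, with denominators bounded independently of $y$. We call them *special*. This notion makes sense over any algebraically closed field of characteristic zero. The de Rham realization of a special element lies in $\operatorname{Fil}^0$.

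The Hodge structure of $Y$ defines a point $P\in X(\mathbb C)$ with $\mathbb L_P=L$. This point is algebraic, and the identification of $\mathbb L_{r,P}$ with the primitive part of $H^2(\overline Y,\mathbb Z_r(1))$ is Galois equivariant over a finite extension of $k$ ([And96], [MP15]). We enlarge $k$ so that both statements hold over $k$.

### 2.2. Metrics and heights

Let $\omega$ be the determinant of the Hodge bundle of $A$. By a *form of weight $n$* we mean a regular section of $\omega^n$.

Extend each place $v$ of $k$ to $\overline{\mathbb Q}$, normalized so that $|p|_v=1/p$ if $v\mid p$. For archimedean $v$, give $\omega$ the Faltings metric. For finite $v$, give it the metric defined by the invariant differentials of a semistable model. If $y\in X(k')$ and $0\ne s\in\omega_y^n$, the stable Faltings height of $A_y$ satisfies
$$n\,[k':\mathbb Q]\,h(y)=-\sum_{u}n_u\log\|s\|_u ,\tag{2.2}$$
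where $u$ runs over the places of $k'$.

Let $\mathcal X^*$ be the normalization in $X$ of the minimal compactification of $\mathcal A_g$ over $\mathbb Z$ ([FC90, Ch. V]). Let $\mathcal X\subset\mathcal X^*$ be the preimage of $\mathcal A_g$. The generic fibre of $\mathcal X^*$ is the Baily–Borel compactification of $X$. Its boundary has dimension at most one, so forms extend across it.

A power of $\omega$ extends to an ample line bundle on $\mathcal X^*$, and this extension induces the metrics at the finite places. Hence a form is bounded at every finite place, and is bounded by $1$ at almost all of them. The Faltings metric has logarithmic singularities along the boundary. Hence a form that vanishes on the boundary is also bounded at the archimedean places.

### 2.3. Special divisors and a Borcherds product

For $m>0$, let $Z(m)\subset X$ be the locus of points $y$ admitting a special element $x\in\mathbb L_y$ with
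$$Q(x)=m,\qquad x\equiv x_0\pmod N.$$
It is a divisor defined over $\mathbb Q$, possibly empty. By (2.1), $P$ lies on no $Z(m)$.

**Proposition 2.1.** *There are a finite set $M$ of positive integers, an integer $\kappa>0$, and a rational section $\Psi$ of $\omega^\kappa$ over $k$, nonzero on every component, such that:*

1. *the divisor of $\Psi$ is supported on $Z:=\bigcup_{m\in M}Z(m)$;*
2. *for every archimedean $v$, the function $\log\|\Psi\|_v$ is integrable on $X(\mathbb C)$ for the invariant measure.*

*Proof.* We use Bruinier's theorem ([Bru17, Theorem 1.1]) in the following case. Consider an even lattice of signature $(n,2)$ with $n\ge3$, and an infinite set of pairs $(m,\mu)$, where $\mu$ is a coset in the dual lattice that represents $m>0$. Then there is a Borcherds product of nonzero weight whose divisor is supported on the corresponding special divisors.

Apply this to the lattice $NL$, the coset $\mu=x_0+NL$, and all positive values of $Q$ on $\mu$. The weakly holomorphic input has a Borcherds product on each component of $X(\mathbb C)$, and the total divisor is a combination of the cycles attached to the pairs $(m,\mu)$ ([Bor98], [Kud03, §1]). This divisor is defined over $\mathbb Q$. Regular functions on $X$ are locally constant, so after raising the product to a power and rescaling it on each component we may take it to be defined over $k$.

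Positive powers of $\omega$ and of $\operatorname{Fil}^1\mathcal V$ are isomorphic, with proportional metrics on each component. A suitable positive or negative power of the product is therefore a section $\Psi$ satisfying (1). Finally, (2) is the integrability of the logarithmic Petersson norm of a Borcherds product in signature $(n,2)$ with $n\ge3$ ([Kud03, §3]). ∎

### 2.4. Hecke correspondences

Let $\ell\equiv1\pmod N$ be a sufficiently large prime. The space $\mathbb L_y/\ell$ acts on $A_y[\ell]$, and $ef+fe=[e,f]$ for any two of its vectors.

For an isotropic line $\langle f\rangle\subset\mathbb L_y/\ell$, the group $C_f=\ker f=\operatorname{im}f$ is Lagrangian of order $\ell^g$. The quotient $A_y/C_f$ defines a point $y_f\in X$. There are
$$d_\ell=(\ell^{20}-1)/(\ell-1)$$
such lines. The isogeny identifies $\mathbb L_{y_f}$ with the Kneser neighbour of $\mathbb L_y$ along $f$, compatibly with the trivializations modulo $N$. In particular, for $x\in\mathbb L_{y_f}$,
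$$\ell x\in\mathbb L_y,\qquad \ell x \bmod \ell\in\langle f\rangle.\tag{2.3}$$

Let $\pi_1,\pi_2:X'\to X$ be the two projections of this Hecke correspondence. They are finite étale of degree $d_\ell$. The isogeny gives an isomorphism $\pi_2^*\omega\cong\pi_1^*\omega$. It is an isometry at finite places $v\nmid\ell$, and a constant multiple of an isometry at archimedean places.

For a rational section $\Phi$ of $\omega^n$, taking the norm of $\pi_2^*\Phi$ along $\pi_1$ gives a rational section $T_\ell\Phi$ of $\omega^{nd_\ell}$. When working at an archimedean place we rescale it by the appropriate constant. Then, for all $v\nmid\ell$,
$$\|T_\ell\Phi(y)\|_v=\prod_f\|\Phi(y_f)\|_v.\tag{2.4}$$

**Lemma 2.2.** *We have $\pi_1\pi_2^{-1}(Z)\subset\bigcup_{m\in M}Z(\ell^2m)$. In particular, no $P_f$ lies on $Z$. Every component of $\operatorname{div}(T_\ell\Psi)$ that is not contained in $Z$ has multiplicity $O(1)$.*

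*Proof.* The inclusion follows from (2.3) and the congruence $\ell\equiv1\pmod N$.

Let $y$ be a very general complex point of a component not contained in $Z$. The Hodge classes in $\mathbb L_y\otimes\mathbb Q$ form a line, so at most $2\#M$ of them have norm in $M$. If $y_f\in Z$, one such class $x$ lies in $\mathbb L_{y_f}$ and is congruent to $x_0$. It does not lie in $\mathbb L_y$, since $y\notin Z$. By (2.3), it therefore determines $\langle f\rangle$.

Thus at most $2\#M$ factors in (2.4) have a zero or pole along the component. Each has bounded order, because the projections are étale. ∎

## 3. Families of abelian varieties over a $p$-adic polydisc

Over $\mathbb C$, the special elements at all points near $P$ lie in the single lattice $\mathbb L_P$. We need a substitute at finite places, including those of bad reduction. The construction below is in the spirit of André's $p$-adic Betti lattices ([And90]). It uses the splitting of the weight filtration studied by Coleman–Iovita ([CI99]).

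**Proposition 3.1.** *Let $v\mid p$. Over a finite extension $E$ of $k_v$, there is a polydisc $U\subset X_E^{\rm an}$ centred at $P$ on which the connection on $H$ is trivial, and there is a finitely generated subgroup $\Lambda\subset\mathcal V_P\otimes E$, such that:*

1. *$Q$ is rational valued and positive definite on $\Lambda$;*
2. *for every $y\in U(\overline E)$, the parallel transport to $P$ of every special element of $\mathbb L_y$ lies in $\Lambda$.*

*In particular, $\Lambda$ has rank at most $21$.*

*Proof.* We enlarge $E$ and shrink $U$ finitely many times.

*Step 1: uniformization.* The point $P$ extends to an $\mathcal O_E$-point of a toroidal compactification of Siegel moduli space with level structure prime to $p$. Choose local coordinates $t=(t_1,\dots,t_{19})$ at $P$, and rescale them by a large power of $p$. Then $A$ extends to a semi-abelian scheme over $R=\mathcal O_E[[t]]$ which is abelian over $R[1/p]$ and constant modulo $p^2$.

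By [FC90, Ch. II–III], it has a Raynaud extension
$$0\to T\to G\to B\to0$$
over $R$, and a period lattice $\Pi\subset G(R[1/p])$. We may assume that $T$ is split. The scheme $G$ is constant modulo $p^2$.

Let $U$ be a closed polydisc inside the open unit polydisc. Over $U$ we have $A=G/\Pi$ analytically. Every endomorphism of a fibre $A_y$ lifts uniquely to an endomorphism of $G_y$ that preserves $\Pi$. The positive definite monodromy pairing on $\Pi$ does not depend on $y$, since a unit of $R[1/p]$ has constant absolute value.

*Step 2: the semi-abelian part.* Write $A^\natural$ and $G^\natural$ for the universal vector extensions, and let $\widehat G$ be the pullback of $A^\natural$ to $G$. Then $A^\natural=\widehat G/\Pi$, and $\widehat G$ is an extension of $\Pi\otimes\mathbb G_a$ by $G^\natural$ (see [CI99]). On Lie algebras we obtain
$$0\to\operatorname{Lie}G^\natural\to H\to\Pi\otimes\mathcal O_U\to0.\tag{3.1}$$

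The groups $A^\natural$ and $G^\natural$ have canonical connections compatible with their group laws, and the connection of $A^\natural$ induces the Gauss–Manin connection on $H$ ([MM74]). Pull it back to $\widehat G$. The map $G^\natural\to\widehat G$ is horizontal: its failure to be so is a homomorphism from $G^\natural$ to a vector group, and every such homomorphism is zero.

The ideal $(p^2)$ has topologically nilpotent divided powers. Hence $\operatorname{Lie}G^\natural$, with its connection, is the value of a crystal that depends functorially on $G\bmod p^2$ ([Mes72], applied to $G[p^\infty]$). This reduction is constant. It follows that, after parallel transport to $P$, the action of an endomorphism of $G_y$ on $\operatorname{Lie}G_y^\natural$ depends only on its reduction modulo $p^2$, and does so additively. By rigidity, that reduction is determined by the induced endomorphism of $\overline G=G_P\otimes\overline{\mathbb F}_p$.

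*Step 3: a horizontal splitting.* Let $\log:\widehat G_y(\overline E)\to H_y$ be the unique homomorphism that extends the logarithm near the identity and is given by Iwasawa's logarithm on $T$. The elements $\log\gamma$, for $\gamma\in\Pi$, split (3.1). This splitting commutes with all endomorphisms of $A_y$.

We claim that it is horizontal. For a section $a$ of $\widehat G$, let $\partial a\in H\otimes\Omega^1_U$ be its covariant derivative, translated to the identity. Then $\partial$ is additive, and $\partial(\exp\xi)=\nabla\xi$ for small sections $\xi$ of $H$. It kills $\Pi$, which maps to the zero section of $A^\natural$. It also kills constant sections of $T$, since a torus has no nonzero analytic homomorphism to a vector group.

After shrinking $U$, each element $\gamma$ of a basis of $\Pi$ has a positive multiple of the form
$$n\gamma=\tau+\exp\xi,$$
with $\tau\in T(E)$ constant and $\xi$ small. Applying $\partial$ gives $\nabla\xi=0$. The constant section $\log\tau$ of $\operatorname{Lie}T$ is horizontal as well. Hence $\log\gamma$ is horizontal, as claimed.

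*Step 4: the lattice.* By Steps 2 and 3, the transports of the endomorphisms of all the $A_y$ are obtained by applying one additive map to their images in the finitely generated group $\operatorname{End}(\overline G)\times\operatorname{End}(\Pi)$.

A symmetric endomorphism is symmetric on the polarized abelian variety $\overline B$. It is self-adjoint on $\Pi$ for the monodromy pairing, and it acts by the transpose on the cocharacter group $\Pi^\vee$ of $T$. These conditions are linear and independent of $y$. On the subgroup where they hold,
$$\operatorname{Tr}(x^2\mid H_P)=\operatorname{Tr}(x^2\mid H_1(\overline B))+2\operatorname{Tr}(x^2\mid\Pi)$$
is a nonnegative integer. It vanishes only if $x$ is zero on $\overline B$, $\Pi$ and $T$. In that case $x=0$, since $\operatorname{Hom}(\overline B,T)=0$.

Let $\Lambda$ be generated by the transports of the special elements. By §2.1(c) it is finitely generated, so we may assume that it is defined over $E$. On $\Lambda$ we have $\operatorname{Tr}(x^2)=2g\,Q(x)$, which proves (1). A basis of $\Lambda$ has invertible Gram matrix and is therefore linearly independent in $\mathcal V_P\otimes E$. This bounds the rank. ∎

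## 4. Heights of Hecke translates

By a theorem of Bogomolov–Zarhin ([BZ09]), we may enlarge $k$ so that $Y$ has ordinary reduction at a set of primes of density one. We may also assume that $k/\mathbb Q$ is Galois and contains $\mu_N$.

Let $\mathcal P$ be the set of sufficiently large primes $\ell$ which split completely in $k$, and above which $Y$ has only ordinary reduction. It has positive density. In particular,
$$\mathcal P\cap[x,x^{\log x}]\neq\emptyset\quad\text{for all large }x.\tag{4.1}$$

**Lemma 4.1.** *Let $\ell\in\mathcal P$, and fix a place of $\overline{\mathbb Q}$ above $\ell$. For all but $O(\ell^{18})$ isotropic lines $\langle f\rangle$, the closure of $C_f$ in the good model of $A_P$ is étale at this place.*

*Proof.* Suppose that an element of $\operatorname{GSpin}(V)$ has eigenvalues $1,t_1^{\pm1},\dots,t_{10}^{\pm1}$ on $V$. Its eigenvalues on the Clifford algebra are then the numbers $c\prod t_i^{\epsilon_i}$ with $\epsilon_i\in\{0,1\}$, for some $c$.

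Apply this first to Frobenius. Since $Y$ is ordinary, exactly one $t_i$ has valuation $\pm1$, and the others are units. So $A_P$ has two slopes which differ by one, and it is ordinary.

Inertia acts by the cyclotomic character on the connected part of $T_\ell A_P$, and trivially on the quotient. Its image therefore contains an element $\sigma$ of order $\ell-1$ whose eigenvalues are $1$ and a primitive $(\ell-1)$-th root of unity $\zeta$. The connected part is the $\zeta$-eigenspace.

By the first paragraph, the eigenvalues of $\sigma$ on $V$ are $\zeta,\zeta^{-1},1,\dots,1$. Let $e\in L\otimes\mathbb Z_\ell$ be a primitive $\zeta$-eigenvector. Since $\zeta^2$ is not an eigenvalue of $\sigma$ on $T_\ell A_P$, the operator $e$ kills the connected part.

If $[e,f]\not\equiv0\pmod\ell$, the relation $ef+fe=[e,f]$ shows that $C_f$ meets the connected part of $A_P[\ell]$ trivially. Its closure is then étale. Only $O(\ell^{18})$ isotropic lines are orthogonal to $e$. ∎

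*Proof of Theorem 1.6.* Take a number field $k'$ over which $A_P$ is semistable and all the $C_f$ are defined. Let $\mathcal C_f$ be the kernel of the isogeny on the semi-abelian models, and $\omega_{\mathcal C_f}$ its module of invariant differentials. Faltings' isogeny formula ([Fal83, Lemma 5]) reads
$$h(P_f)-h(P)=\frac g2\log\ell-\frac{\log\#\omega_{\mathcal C_f}}{[k':\mathbb Q]} .$$

The last term is a weighted average, over the places above $\ell$, of numbers between $0$ and $g\log\ell$. The number attached to a place is zero if $\mathcal C_f$ is étale there. Lemma 4.1 therefore gives
$$\sum_fh(P_f)=\frac g2\,\ell^{19}\log\ell+O(\ell^{19}).\tag{4.2}$$

The family $(P_f)$ is Galois stable over $k$. By Lemma 2.2, $\Psi$ has neither a zero nor a pole at any $P_f$. So (2.2) gives
$$-\sum_vn_vF_v(\ell)=\kappa\,[k:\mathbb Q]\sum_fh(P_f),$$
and the theorem follows from (4.2). ∎

## 5. Local estimates

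In §§5.1–5.4 we fix a place $v$, on which the constants may depend. The prime $\ell\in\mathcal P$ is large, and in particular $v\nmid\ell$.

### 5.1. Local equations

If $v$ is finite, take $U$ and $\Lambda$ from Proposition 3.1. If $v$ is archimedean, let $U$ be a small closed coordinate ball in $X(\mathbb C)$ centred at the image of $P$, and let $\Lambda$ be the fibre of $\mathbb L$ at its centre.

In both cases we have coordinates $t$ with $t(P)=0$. We shrink $U$ so that it does not meet $Z$, and we fix a Euclidean norm $|\cdot|$ on $\Lambda\otimes\mathbb R$.

Let $w(t)$ be the parallel transport to $P$ of a frame of $\operatorname{Fil}^1\mathcal V$. For $x\in\Lambda$ put
$$\lambda(x)=[x,w(0)],\qquad \phi_x(t)=\ell^{-1}[x,w(t)].$$
The map $\lambda$ is additive and does not depend on $\ell$.

**Lemma 5.1.** *After shrinking $U$ independently of $\ell$, the following holds. Let $x\in\Lambda$ satisfy $Q(x)\in\ell^2M$, and suppose that $\phi_x$ has a zero in $U$. Then $|x|\ll\ell$, and the gradient of $\phi_x$ on $U$ is bounded above and below by positive constants. If $|\phi_x(0)|_v$ is small, then $\phi_x$ has a zero at distance $O(|\phi_x(0)|_v)$ from the origin. If $v$ is finite, then $\phi_x$ is irreducible in the Tate algebra of $U$.*

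*Proof.* For finite $v$, the bound $|x|\ll\ell$ holds because $Q$ is definite on $\Lambda$. For archimedean $v$, it holds because $x$ is orthogonal to a negative plane belonging to a fixed compact set. In both cases the vector $\xi=x/\ell$ is $v$-adically bounded, and $Q(\xi)\in M$.

At a zero $t_0$ of $\phi_x$, §2.1(b) gives
$$\xi=a_0w(t_0)+\sum_j a_j\,\partial_jw(t_0)$$
with bounded coefficients. Pairing with $\xi$ gives
$$2Q(\xi)=\sum_ja_j\,\partial_j\phi_x(t_0).$$
So the gradient at $t_0$ is bounded below.

The higher order terms of $\phi_x$ are uniformly bounded, so on a sufficiently small $U$ the linear term dominates them. The existence of a nearby zero then follows from Newton's method in one coordinate. For finite $v$, the reduction of the normalized power series $\phi_x$ has degree one, so $\phi_x$ is irreducible. ∎

### 5.2. The size of a Hecke translate on $U$

Fix a frame of $\omega$ near $U$, and let $s_\ell$ be the meromorphic function that represents $T_\ell\Psi$ in this frame. By (2.4),
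$$F_v(\ell)=\log|s_\ell(0)|_v+O(\ell^{19}).\tag{5.1}$$

For a meromorphic function $s$ on $U$, let $\mathfrak m(s)$ be the mean of $\log|s|$ over $U$ if $v$ is archimedean. If $v$ is finite, let $\mathfrak m(s)$ be the logarithm of the Gauss norm of $s$. In both cases $\mathfrak m(ss')=\mathfrak m(s)+\mathfrak m(s')$.

**Proposition 5.2.** *We have $\mathfrak m(s_\ell)=O(\ell^{19})$.*

*Proof.* Suppose first that $v$ is archimedean. Both projections of the Hecke correspondence are local isometries of degree $d_\ell$. Hence
$$\int_{X(\mathbb C)}\bigl|\log\|T_\ell\Psi\|_v\bigr|\le d_\ell\int_{X(\mathbb C)}\bigl|\log\|\Psi\|_v\bigr| ,$$
and Proposition 2.1(2) gives the result.

Now let $v$ be finite. Write $\Psi$ as a quotient of two forms, each nonzero on every component. It suffices to prove, for such a form $\Phi$, that
$$\log\sup_U\|T_\ell\Phi\|_v=O(d_\ell).\tag{5.2}$$
We may replace $\Phi$ by a fixed power. By (2.4) and §2.2 we have $\sup_X\|T_\ell\Phi\|_v\le e^{O(d_\ell)}$, so only the lower bound needs proof.

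Replace $\mathcal X^*$ by the normalization of its base change to $\mathcal O_E$. Let $\Sigma$ be the finite set of valuations attached to the components of its special fibre. We first show that the Hecke correspondence preserves $\Sigma$.

Let $\mathcal X_i'$ be the normalization of $\mathcal X^*$ in $X'_E$ along $\pi_i$, and let $n$ be sufficiently divisible. The scheme $\mathcal X_i'$ is normal, and the boundary of its generic fibre has codimension at least two. So the sections of $\pi_i^*\omega^n$ on $\mathcal X'_i$ are exactly the sections on $X'_E$ of supremum norm at most $1$.

The isomorphism $\pi_2^*\omega\cong\pi_1^*\omega$ is an isometry. It therefore identifies the two graded rings of sections, and taking Proj gives $\mathcal X'_1=\mathcal X'_2$. Consequently $\pi_1^{-1}\Sigma=\pi_2^{-1}\Sigma$, since both sets correspond to the components of the special fibre of this scheme.

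For $\eta\in\Sigma$, the number $\log\|T_\ell\Phi\|_\eta$ is thus a sum of $d_\ell$ terms, counted with multiplicity, of the form $\log\|\Phi\|_{\eta'}$ with $\eta'\in\Sigma$. Hence
$$\log\|T_\ell\Phi\|_\eta=O(d_\ell)\qquad(\eta\in\Sigma).\tag{5.3}$$

Let $\mathcal X_0$ be the component of $\mathcal X^*$ whose generic fibre contains $U$. Graded Noether normalization on the special fibre gives a finite surjective map
$$\nu:\mathcal X_0\to\mathbb P^{19}_{\mathcal O_E}$$
such that $\nu^*\mathcal O(1)$ is a power of $\omega$. The norm $\mathcal N$ of $T_\ell\Phi$ along $\nu$ is a homogeneous polynomial of degree $O(d_\ell)$. The valuations above the Gauss valuation belong to $\Sigma$. By (5.3), the Gauss norm of $\mathcal N$ is at least $e^{-O(d_\ell)}$.

The map $\nu$ is generically étale in characteristic zero. After enlarging $E$, the image $\nu(U)$ therefore contains a polydisc of some fixed radius $\varrho\le 1$ inside the unit polydisc of a standard affine chart. On this polydisc, the supremum of $|\mathcal N|$ is at least $\varrho^{\deg\mathcal N}$ times the Gauss norm of $\mathcal N$. So there is $y\in U$ with $\|\mathcal N(\nu(y))\|_v\ge e^{-O(d_\ell)}$. On the other hand,
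$$\|\mathcal N(\nu(y))\|_v\le\|T_\ell\Phi(y)\|_v\,\bigl(\sup_X\|T_\ell\Phi\|_v\bigr)^{\deg\nu-1}.$$
Together with the upper bound, this proves (5.2). ∎

### 5.3. A Jensen formula

By Lemma 2.2 and the defining property of $\Lambda$, the divisor of $s_\ell$ on $U$ is contained in the union of the hypersurfaces $\phi_x=0$ with $x\in\Lambda$ and $Q(x)\in\ell^2M$. By Lemma 5.1, only finitely many of these meet $U$.

For finite $v$, each of them is irreducible. For archimedean $v$, each is the intersection of $U$ with a connected subdomain of the period domain, along which $T_\ell\Psi$ has constant order. Choose one vector $x$ for each hypersurface that occurs in the divisor, and let $\Xi(\ell)$ be the set of these vectors. Then
$$s_\ell=u\prod_{x\in\Xi(\ell)}\phi_x^{\,n_x},$$
where $u$ has neither zeros nor poles on $U$.

Since $U\cap Z=\emptyset$, Lemma 2.2 gives $n_x=O(1)$. It also shows that $P$ is not on the divisor, so $\lambda(x)\neq0$ for all $x\in\Xi(\ell)$. Define the *depth* of $x\in\Xi(\ell)$ by
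$$\delta(x)=\max\bigl(0,-\log|\lambda(x)/\ell|_v\bigr).$$

**Proposition 5.3.** *We have $\#\Xi(\ell)\ll\ell^{19}$ and*
$$|F_v(\ell)|\ll\ell^{19}+\sum_{x\in\Xi(\ell)}\delta(x).$$

*Proof.* The first bound follows from Lemma 5.1 and Lemma A.1.

We have $\log|u(0)|_v=\mathfrak m(u)$. At an archimedean place this is the mean value property. At a finite place it holds because units of a Tate algebra have constant absolute value. By Lemma 5.1, $\mathfrak m(\phi_x)=O(1)$ and $|\phi_x(0)|_v\ll1$. Therefore
$$\log|s_\ell(0)|_v=\mathfrak m(s_\ell)-\sum_xn_x\bigl(\delta(x)+O(1)\bigr).$$
Now apply (5.1) and Proposition 5.2. ∎

### 5.4. Two bounds for deep vectors

**Lemma 5.4.** *For $0<\epsilon<1$, the number of $x\in\Xi(\ell)$ with $\delta(x)\ge\epsilon\log\ell$ is $O_\epsilon(\ell^{19-\epsilon/22})$.*

*Proof.* Suppose that $v$ is archimedean. The projection of such an $x$ to the negative plane of $P$ has size $O(\ell^{1-\epsilon})$. As $Q(x)\in\ell^2M$, the vector $x$ lies within $O(\ell^{1-\epsilon})$ of one of $\#M$ spheres of dimension $18$ and radius $\asymp\ell$. This region is covered by $O(\ell^{18\epsilon})$ cubes of side $\ell^{1-\epsilon}$.

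Fix a basis of $\Lambda$ whose first two vectors span a definite plane. In each cube there are $O(\ell^{19(1-\epsilon)})$ choices for the other $19$ coordinates. By Lemma A.2, each choice leaves $\ell^{o(1)}$ solutions. The total is at most $\ell^{19-\epsilon+o(1)}$.

Now suppose that $v\mid p$. If $\Lambda$ has rank at most $20$, Lemma A.1 gives $\#\Xi(\ell)\ll\ell^{18}$. Otherwise $\Lambda$ spans $\mathcal V_P\otimes E$, so $\lambda\ne0$. The vectors to be counted lie in the sublattice
$$\Lambda'=\{x\in\Lambda:|\lambda(x)|_v\le\ell^{-\epsilon}\}.$$

A fixed vector outside $\ker\lambda$ has order $\gg\ell^\epsilon$ in $\Lambda/\Lambda'$. On the other hand, $\Lambda'\supset p^n\Lambda$ for some $p^n\ll\ell^\epsilon$. A Minkowski reduced basis $e_1,\dots,e_{21}$ of $\Lambda'$ therefore satisfies
$$1\ll|e_i|\ll\ell^\epsilon,\qquad |e_{21}|\gg\ell^{\epsilon/21}.$$

In this basis, the $i$-th coordinate of $x$ is $O(\ell/|e_i|)$. So there are $O(\ell^{19-\epsilon/21})$ choices for the last $19$ coordinates. By Lemma A.2, each choice leaves $\ell^{o(1)}$ solutions. ∎

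**Lemma 5.5.** *For large $\ell$, every $x\in\Xi(\ell)$ satisfies $\delta(x)\le\ell^{20}$.*

*Proof.* Choose forms $\Phi_0,\dots,\Phi_n$ over $k$, all of the same weight, whose common zero locus in the Baily–Borel compactification is the union of $Z$ and the boundary. No $P_f$ lies in this locus. Hence there is an integer $1\le a\le nd_\ell+1$ such that $\Phi=\sum a^i\Phi_i$ vanishes at no $P_f$.

By §2.2, the logarithm of $\sup\|\Phi\|_u$ is at most $O(\log\ell)$ at each place $u$ in a fixed finite set, and is at most zero at all other places. It follows from (2.2) and (4.2) that
$$\log\|T_\ell\Phi(P)\|_v=\sum_f\log\|\Phi(P_f)\|_v\ge-O(\ell^{19}\log\ell).$$

The form $T_\ell\Phi$ is bounded on $U$ by $\exp O(\ell^{19}\log\ell)$. It vanishes on $\pi_1\pi_2^{-1}(Z)$, and hence on the hypersurface $\phi_x=0$. If $\delta(x)$ is large, Lemma 5.1 provides a point of this hypersurface at distance $O(e^{-\delta(x)})$ from $P$. The Schwarz lemma then gives
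$$\log\|T_\ell\Phi(P)\|_v\le-\delta(x)+O(\ell^{19}\log\ell).$$
Comparing the two inequalities, we get $\delta(x)\ll\ell^{19}\log\ell$. ∎

### 5.5. A gap principle

We now restore the place $v$ to the notation.

**Proposition 5.6.** *Let $S$ be a finite set of places, and let $0<\eta<1$. For infinitely many $\ell\in\mathcal P$ we have $\delta_v(x)\le\ell^\eta$ for all $v\in S$ and all $x\in\Xi_v(\ell)$.*

*Proof.* Suppose not. Then every large $\ell\in\mathcal P$ admits a place $v\in S$ and a vector $x\in\Xi_v(\ell)$ with $\delta_v(x)>\ell^\eta$.

Using (4.1), choose an increasing chain of $21\#S+1$ large primes in $\mathcal P$ with two properties. First, consecutive members $\ell<\ell'$ satisfy $(\ell')^\eta\ge2\ell^{20}$. Second, the logarithm of the last member is bounded by a fixed power of the logarithm of the first.

Some place $v$ occurs for $22$ members $\ell_1<\dots<\ell_{22}$ of the chain. Let $x_1,\dots,x_{22}\in\Lambda_v$ be the corresponding vectors. The rank of $\Lambda_v$ is at most $21$, and $|x_i|\ll\ell_{22}$. By Cramer's rule there is a nontrivial relation
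$$\sum_i c_ix_i=0,\qquad c_i\in\mathbb Z,\quad |c_i|\ll\ell_{22}^{21}.$$

Let $j$ be the least index with $c_j\ne0$. Then $j<22$, since $x_j\neq 0$. Whether $v$ is finite or not, $\log|c_i|_v=O(\log\ell_{22})$ for every nonzero $c_i$. Applying $\lambda_v$ to the relation therefore gives
$$\delta_v(x_j)\ge\min_{i>j}\delta_v(x_i)-O(\log\ell_{22})\ge2\ell_j^{20}-O(\log\ell_{22}).$$
If the first prime of the chain is large enough, this contradicts Lemma 5.5. ∎

*Proof of Theorem 1.7.* We may assume that $\epsilon<1$. Take $\ell$ as in Proposition 5.6, with $\eta=\epsilon/23$.

In Proposition 5.3, the vectors of depth less than $\epsilon\log\ell$ contribute $O(\epsilon\,\ell^{19}\log\ell)$, with a constant independent of $\epsilon$. By Lemma 5.4, the remaining vectors contribute
$$O_\epsilon(\ell^{19-\epsilon/22+\epsilon/23})=o(\ell^{19}).$$
Thus $|F_v(\ell)|\le C\epsilon\,\ell^{19}\log\ell$ for all $v\in S$ and infinitely many $\ell\in\mathcal P$, with $C$ independent of $\epsilon$. Since $\epsilon$ is arbitrary, the theorem follows. ∎

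## 6. Proof of the main result

### 6.1. Vanishing on the geometric fibre

**Lemma 6.1.** *There is a finite set $S_0$ of places of $k$, containing the archimedean ones and independent of $\ell$, with the following property. If $v\notin S_0$ and $F_v(\ell)\ne0$, then $\alpha_{\mathfrak P}=0$ for the chosen prime $\mathfrak P$ above $v$.*

*Proof.* After inverting a fixed integer divisible by $2N$, we may assume the following:

- $Y$ and $A_P$ have good reduction;
- $\mathcal X$ is smooth, and $A$ extends to an abelian scheme over it;
- the local systems $\mathbb L_r$ for $r\mid N$, and the trivialization modulo $N$, extend to $\mathcal X$;
- $\Psi$ generates $\omega^\kappa$ away from the closure $\mathcal Z$ of $Z$.

Let $S_0$ consist of the archimedean places and the places dividing this integer.

Let $v\notin S_0$. Each $A_{P_f}$ is isogenous to $A_P$, so $P_f$ extends to an integral point of $\mathcal X$ at $\mathfrak P$. This holds also when $v\mid\ell$.

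If $F_v(\ell)\ne0$, then some $P_f$ reduces to a point of $\mathcal Z$. Since $\mathcal Z$ is flat, this point is also the reduction of some $y\in Z(\overline k_v)$. The point $y$ has a special element congruent to $x_0$ modulo $N$. Its $r$-adic realizations are fixed by an open subgroup of the local Galois group.

Transport these realizations from $y$ to $P_f$ through their common reduction, and then to $P$ through the isogeny, whose degree is prime to $N$. We obtain vectors $x_r\in L\otimes\mathbb Z_r$, for $r\mid N$, which are congruent to $x_0$ modulo $N$ and are fixed by a power of Frobenius.

The Tate conjecture holds for K3 surfaces over finite fields of odd characteristic ([MP15]), and the $r$-adic cycle class map has torsion-free cokernel. Hence $x_r\in\operatorname{Pic}(\overline Y_{\mathfrak P})\otimes\mathbb Z_r$. So the class of $x_0$ in $H^2(\overline Y_{\mathfrak P},\mu_N)$ comes from a line bundle, and $\alpha_{\mathfrak P}=0$. ∎

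*Proof of Theorem 1.3.* We may assume that $\alpha\ne0$. Suppose that $\alpha_{\mathfrak P}$ vanishes in only finitely many residue characteristics. Let $S$ consist of $S_0$ and all places of these characteristics. By Lemma 6.1, $F_v(\ell)=0$ for all $v\notin S$ and all $\ell\in\mathcal P$.

By Theorem 1.7, for any $\epsilon>0$ there are infinitely many $\ell\in\mathcal P$ with
$$\Bigl|\sum_vn_vF_v(\ell)\Bigr|\le\epsilon\Bigl(\sum_{v\in S}n_v\Bigr)\ell^{19}\log\ell .$$
For small $\epsilon$ this contradicts Theorem 1.6. ∎

### 6.2. Descent to the residue field

We now return to the original field $k$. We shall use the fact that the order of a finite order automorphism of a lattice of rank $n$ has no prime factor greater than $n+1$.

*Proof of Corollary 1.4.* The kernel of $\operatorname{Br}(Y_{\mathfrak p})\to\operatorname{Br}(\overline Y_{\mathfrak P})$ is $H^1(\mathbb F_{\mathfrak p},\operatorname{Pic}\overline Y_{\mathfrak P})$. This group is killed by the order of Frobenius on $\operatorname{Pic}\overline Y_{\mathfrak P}$.

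In the first case, that order is prime to the order of $\alpha$, because the Picard number is at most $22$. In the second case, for $\mathfrak p\nmid3$, Frobenius has finite order and is trivial modulo $3$, so it is trivial. In either case $\alpha_{\mathfrak P}=0$ implies $\alpha_{\mathfrak p}=0$, and Theorem 1.3 applies. ∎

*Proof of Theorem 1.5.* If the Galois action on $\operatorname{Pic}\overline Y$ is nontrivial, the conclusion holds at every good prime whose Frobenius acts trivially on it. So assume that the action is trivial.

Let $T$ be the transcendental lattice tensored with $\mathbb Z_r$. Since $H^2$ is unimodular,
$$T^\vee=(H^2/\operatorname{Pic}\overline Y)\otimes\mathbb Z_r,$$
and $T^\vee/T$ is the $r$-part of the discriminant group of $\operatorname{Pic}\overline Y$. This group is nonzero and has trivial Galois action. Choose $z\in T^\vee\setminus T$, and choose $a$ with $r^aT^\vee\subset T$.

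Apply Theorem 1.3 to the Brauer class represented by $z/r^a$. In infinitely many characteristics, the group
$$W=\operatorname{Pic}\overline Y_{\mathfrak P}/\operatorname{Pic}\overline Y$$
contains an element whose image $x\in T^\vee$ satisfies $x\equiv z\pmod T$.

Let $n$ be the order of the Frobenius element $\varphi$ on $W\otimes\mathbb Q$. This space has dimension at most $22-\rho<r-1$, so $r\nmid n$. Hence
$$\sum_{i=0}^{n-1}\varphi^ix\equiv nz\not\equiv0\pmod T.$$
Thus $W\otimes\mathbb Q$ has a nonzero Frobenius invariant. Since $\varphi$ has finite order on $\operatorname{Pic}\overline Y_{\mathfrak P}$, we conclude that $\operatorname{Pic}(Y_{\mathfrak p})$ has rank greater than $\rho=\operatorname{rank}\operatorname{Pic}(Y)$. ∎

## 7. Concluding remarks

1. The argument gives no estimate for the number of primes in Theorem 1.3 below a given bound. Nor does it show that they can be chosen to be primes of ordinary reduction. When $\rho=20$ they are necessarily supersingular.

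2. Theorem 1.3 concerns the geometric fibre. By Corollary 1.4, vanishing over the residue field holds for every $\alpha$ after one finite extension of $k$ that depends only on $Y$. We have not proved it over the original field when the order of $\alpha$ has a prime factor at most $23$. Similarly, we do not know whether the hypothesis on the discriminant in Theorem 1.5 can be removed.

3. The point $P$ was never assumed to be Hodge generic. We only used that it avoids the divisors $Z(m)$, which is the content of (2.1). This is why surfaces of large Picard number, and those with real or complex multiplication, need no separate treatment.

## Appendix A. Counting lattice points

We record the two classical estimates used in §5.

**Lemma A.1.** *Let $Q$ be a nondegenerate rational quadratic form on $\mathbb Z^n$ which is either positive definite or of signature $(19,2)$. For $B\ge1$, uniformly in $m$,*
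$$\#\{x\in\mathbb Z^n:|x|\le B,\ Q(x)=m\}\ll_Q B^{\max(n-2,\,4)}.$$

*Proof.* The bound is trivial if $n\le4$. Otherwise, pass to an overlattice with an orthogonal basis, at least five of whose vectors have positive norm. There are $O(B^{n-5})$ choices for the other coordinates.

It remains to count the representations of a number of size $O(B^2)$ by a fixed positive definite form in five variables. There are $O(B^3)$ of these ([Iwa97, Ch. 11]). ∎

**Lemma A.2.** *Let $q\in\mathbb Z[x_1,x_2]$ have degree two, definite quadratic part, and coefficients bounded by $B$. For every $\epsilon>0$, the equation $q=0$ has $O_\epsilon(B^\epsilon)$ integral solutions.*

*Proof.* Completing the square maps the solutions injectively to integral solutions of
$$y_1^2+\Delta y_2^2=R,$$
where $\Delta>0$ and $|R|\ll B^{O(1)}$. If $R\le0$, there is at most one solution.

If $R>0$, each solution gives an algebraic integer of norm $R$ in $\mathbb Q(\sqrt{-\Delta})$. There are at most $6\tau(R)$ of these, where $\tau$ is the divisor function. The result follows from the bound $\tau(R)\ll_\epsilon R^\epsilon$. ∎
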